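\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}

\title{Failure of Efimov's theorem for three-manifolds in $\R^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a complete immersed three-manifold in $\R^5$ with sectional curvature at most $-1$ and bounded second fundamental form.
\end{abstract}

\maketitle

\section{Introduction}

The Gauss equation forces an $n$-dimensional submanifold of Euclidean space with negative sectional curvature to have codimension at least $n-1$ \cite{Ot54}. In this lowest codimension there are many local examples, but completeness is a severe restriction. Hilbert proved that the hyperbolic plane has no isometric immersion into $\R^3$ \cite{Hi01}, and Efimov extended this to all complete surfaces with curvature at most $-1$ \cite{Ef64}.

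Both theorems have conjectural counterparts for $n$-manifolds in $\R^{2n-1}$. For constant curvature the conjecture is due to Moore \cite{Mo72}, cf.\ \cite[p.~682]{Ya82}. It holds for manifolds that are not simply connected \cite{Ni98} and for immersions with bounded second fundamental form \cite{DOV20}, and a proof in general is proposed in the preprint \cite{Mo25}. These arguments use the flatness of the normal bundle, which follows from constant curvature. The counterpart of Efimov's theorem asserts that no complete $n$-manifold with sectional curvature at most $-1$ can be isometrically immersed into $\R^{2n-1}$, see \cite[Section~4]{CFM15}. In the opposite direction, Guimar\~aes recently immersed hyperbolic $n$-space into $\R^{2n}$ with bounded second fundamental form \cite{Gu26}.

We show that the counterpart of Efimov's theorem is false for $n=3$.

\begin{thm}\label{thm:main}
There is a smooth immersion $X\colon\R^3\to\R^5$ with bounded second fundamental form whose induced metric is complete and has sectional curvature at most $-1$.
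\end{thm}

The curvature is thus pinched between two negative constants. By \cite{DOV20} it cannot be constant, and by \cite{Ot54} the dimension $5$ cannot be lowered. Theorem~\ref{thm:main} also contrasts with the theorem of Smyth and Xavier that no complete hypersurface of $\R^4$ has Ricci curvature at most $-1$ \cite{SX87}. We do not decide the corresponding question for $n\geq4$.

As in Nash's construction \cite{Na54}, our immersion has two widely separated scales. At the large scale it follows a surface in $\R^5$ that solves the heat equation. At the small scale it consists of curves that move in the three-dimensional normal spaces of this surface. The Gauss equation turns negativity of the curvature into a differential inequality for a single moving curve in $\R^3$, see Section~\ref{sec:reduction}.

This inequality forces the length of the curve to grow exponentially. To keep its curvature from decaying we have to create new turns again and again. The same need arises in \cite{Gu26}, where the winding of a circle is changed with the help of the additional dimension. We instead let the curve run over tiny pieces of a minimal surface of Enneper type, each of which adds two turns, and then flatten it again, see Section~\ref{sec:motion}. These pieces play a role similar to that of the singular points and branch points in \cite{Ro66,SV21}, but they are smooth.

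\section{Preliminaries and reduction to moving curves}\label{sec:reduction}

In this section we introduce the differential inequality and deduce Theorem~\ref{thm:main} from the existence of a solution with uniform bounds.

\subsection{Gauss equation and admissible motions}

A symmetric bilinear map $B$ with values in a Euclidean space defines a symmetric form on bivectors,
\[
M(a\wedge b,c\wedge d)=\ip{B(a,d)}{B(b,c)}-\ip{B(a,c)}{B(b,d)}.
\]
If $B$ is the second fundamental form of an immersion into Euclidean space, the Gauss equation reads $M(a\wedge b,a\wedge b)=-\sec(a,b)\,|a\wedge b|^2$.

Fix $w>0$ and let $e_3$ be the vertical unit vector of $\R^3$. A \emph{motion} is a smooth map $y(\theta,t)\in\R^3$ with $y_\theta\neq0$. Let $\perp$ denote the projection onto $y_\theta^\perp$. On a vector space with basis $\partial_0,\partial_\theta,\partial_t$ we define $B$ by
\begin{equation}\label{eq:B}
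\begin{aligned}
B_{00}&=V=y_t^\perp,& B_{0\theta}&=0,& B_{0t}&=W=we_3^\perp,\\
B_{\theta\theta}&=\kappa=y_{\theta\theta}^\perp,& B_{\theta t}&=V'=y_{\theta t}^\perp,& B_{tt}&=A=y_{tt}^\perp.
\end{aligned}
\end{equation}
In the basis $\partial_0\wedge\partial_\theta$, $\partial_0\wedge\partial_t$, $\partial_\theta\wedge\partial_t$ we have
\begin{equation}\label{eq:M}
M=\begin{pmatrix}
-\ip V\kappa&-\ip V{V'}&\ip W\kappa\\
-\ip V{V'}&|W|^2-\ip VA&\ip W{V'}\\
\ip W\kappa&\ip W{V'}&|V'|^2-\ip\kappa A
\end{pmatrix}.
\end{equation}
We call $y$ \emph{admissible} if $M$ is positive definite everywhere. Under time-dependent changes of the parameter $\theta$ the map $B$ transforms as a tensor, so admissibility is preserved. We can therefore pass to a \emph{normal} parametrization, in which $y_t\perp y_\theta$.

A normally parametrized motion of complete curves is \emph{uniformly admissible} if two conditions hold. First, $M\geq c>0$ whenever $\theta$ is arclength at the time considered. Second, $V$ and the unit tangent are bounded together with each of their derivatives with respect to arclength and time.

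\begin{prop}\label{prop:motion}
For some $w>0$ there is a uniformly admissible motion $y\colon\R\times\R\to\R^3$.
\end{prop}

We prove this in Section~\ref{sec:motion}. For such a motion let $\theta$ be arclength at time $t_0$. Then $\log|y_\theta|=-\int_t^{t_0}M_{11}$, where $M_{11}\geq c$ is computed with respect to arclength at each time. Differentiating this identity in $\theta$, we obtain by induction
\begin{equation}\label{eq:decay}
|\partial_\theta^jy|+|\partial_\theta^jV|\leq C_je^{-c(t_0-t)}\qquad(t\leq t_0,\ j\geq1).
\end{equation}

\subsection{A surface solving the heat equation}

On the $(s,t)$-plane let $D=e^{-t/2}\partial_s$. We call a function \emph{tame} if it and each of its iterated derivatives by $D$ and $\partial_t$ are bounded. The next proof uses lacunary series, as in the construction of Bloch functions with large derivatives in \cite{RU91}.

\begin{lem}\label{lem:heat}
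There is a smooth map $x\colon\R^2\to\R^5$ such that $x_t=-D^2x$, the map $Dx$ is tame, and $\inf|Dx\wedge D^2x\wedge D^3x|>0$.
\end{lem}

\begin{proof}
For a large $N$ put $k_j=N^je^{-t/2}$, $\varphi_j=N^js$, $m=(1-N^{-2})/2$ and $\psi_j=m\varphi_j$, where $j\in\Z$. In $\mathbb C\times\mathbb C\times\R$ we define
\[
x=\Big(\sum_{j\text{ odd}}e^{-k_j^2+i\varphi_j},\ \sum_{j\text{ even}}e^{-k_j^2+i\varphi_j},\ \sum_je^{-m^2k_j^2}\sin\psi_j\Big),
\]
subtracting from each term its value at the origin. The first two claims follow by termwise differentiation.

For the third, shift the index so that $N^{-1/2}\leq k_0\leq N^{1/2}$. This at most interchanges the first two components. By compactness it suffices to show that the series for $Q(D)Dx$ does not vanish for any real polynomial $Q\neq0$ of degree at most two, any such $k_0$, and any phases $\varphi_j,\psi_j\in\R/2\pi\Z$ with $2\psi_j=\varphi_j-\varphi_{j-2}$.

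Suppose that it vanishes. Normalize $q(T)=Q(k_{-1}T)$ so that its largest coefficient has modulus $1$, and divide the series by $k_{-1}$. In the first two components the $j$-th term becomes
\[
iN^{j+1}q(iN^{j+1})e^{-k_j^2+i\varphi_j}.
\]
In all components the terms with $j\geq1$ add up to less than any power of $N$ as $N\to\infty$. The odd terms give $q(i)=O(N^{-2})$, so the coefficients of $q$ are within $O(N^{-2})$ of those of $\pm(1+T^2)$. The even terms then give
\[
N^3e^{-k_0^2+i\varphi_0}=(1+o(1))N^{-1}e^{i\varphi_{-2}}.
\]
Hence $e^{-k_0^2}=(1+o(1))N^{-4}$ and $|\cos\psi_0|=1+o(1)$. In the last component the term with $j=0$ is $mNe^{-m^2k_0^2}\re(q(imN)e^{i\psi_0})$. Its modulus is $(1+o(1))N^2/8$, while the other terms add up to $O(1)$. This is a contradiction for large $N$.
\end{proof}

Thus $x$ is an immersion, and the normal component $W_x$ of $Dx_t=-D^3x$ is tame and bounded away from zero. The orthogonal complement of $W_x$ in the normal bundle is a plane bundle with curvature form $\Omega e^{t/2}\dd s\wedge\dd t$ for a tame function $\Omega$. This form has the primitive
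\[
-\Big(\int_{-\infty}^t\Omega(s,t')e^{t'/2}\dd t'\Big)\dd s,
\]
whose value on $D$ is tame. Since $\R^2$ is simply connected, the primitive is the connection form of an orthonormal frame, and this frame is tame. We obtain a tame family of conformal linear maps $E(s,t)$ from $\R^3$ onto the normal spaces of $x$ with $E(we_3)=W_x$.

\subsection{Proof of Theorem~\ref{thm:main}}

The curves of Proposition~\ref{prop:motion} need not stay in a bounded set. We therefore attach their velocities to $x$ and let the accumulated displacement evolve by the same equation as $x$.

Let $\chi$ be an even cutoff function with $\chi(0)=1$ and let $\lambda>0$. For $t'\leq t$ we define $F(\cdot,t;t')$ by applying to $E(\cdot,t')$, as a function of $e^{t'/2}s$, the Fourier multiplier
\[
\chi(\xi/\lambda)\exp\big((1-e^{t'-t})\xi^2\big).
\]
Then $F_t=-D^2F$. The convolution kernels form a bounded family of Schwartz functions. So $F$ and its derivatives by $D,\partial_t,\partial_{t'}$ are bounded, and its derivatives of positive order by $D,\partial_t$ are $O(e^{-(t-t')/2})$. The family $\hat E(s,t)=F(s,t;t)$ is tame. Given $\eta>0$, we fix $\lambda$ so large that $|\hat E-E|\leq\eta$.

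Let $V=y_t$ be the velocity of the motion from Proposition~\ref{prop:motion}. For small $\delta>0$ we set
\[
X(s,\theta,t)=x(s,t)+\delta\int_{-\infty}^tF(s,t;t')\,V(\theta,t'/\delta^2)\,\dd t'.
\]
More precisely, we integrate from $-T$, subtract the value at the origin, and let $T\to\infty$. By \eqref{eq:decay} and the bounds on $F$, all derivatives converge locally uniformly, so $X$ is smooth.

We compute at a fixed point and take $\theta$ to be arclength at time $t/\delta^2$. Derivatives of $y$ are evaluated at $(\theta,t/\delta^2)$. In the $\theta$-derivatives we substitute $t'=\delta^2\tau$ and use \eqref{eq:decay} together with $F(s,t;t')=\hat E(s,t)+O(t-t')$. This gives
\begin{align*}
DX&=Dx+O(\delta),& X_t&=x_t+O(\delta),\\
\delta^{-3}X_\theta&=\hat Ey_\theta+O(\delta^2),& \delta^{-3}X_{\theta\theta}&=\hat Ey_{\theta\theta}+O(\delta^2),\\
\delta^{-1}X_{\theta t}&=\hat Ey_{\theta t}+O(\delta^2),& \delta X_{tt}&=\hat Ey_{tt}+O(\delta),\\
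DX_t&=Dx_t+O(\delta),& \delta^{-2}DX_\theta&=O(\delta),
\end{align*}
with constants that depend on $\eta$ but not on the point. Moreover, the heat equations for $x$ and $F$ give the exact identity
\[
D^2X=-X_t+\delta\hat Ey_t.
\]

Choose first $\eta$ and then $\delta$ small. Then $X$ is an immersion whose normal plane is uniformly close to $E(y_\theta^\perp)$. In the basis
\[
\delta^{-1/2}D,\qquad\delta^{-3/2}\partial_\theta,\qquad\delta^{1/2}\partial_t
\]
its second fundamental form is as close as we wish to $E\circ B$, with $B$ from \eqref{eq:B}, uniformly on $\R^3$. It is therefore bounded, and its form $M$ is uniformly positive definite because $E$ is conformal. For our fixed $\delta$ the Gram matrix of the basis and its inverse are bounded. Hence $X$ has bounded second fundamental form and sectional curvature at most some negative constant.

Finally, fix $\theta$ to be arclength at time $0$. The induced metric is bi-Lipschitz to
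\[
\dd t^2+e^t\dd s^2+|y_\theta(\theta,t/\delta^2)|^2\dd\theta^2,
\]
which is complete. A homothety makes the curvature at most $-1$. \qed

\section{Construction of the motion}\label{sec:motion}

It remains to prove Proposition~\ref{prop:motion}. We work with piecewise smooth motions whose curve and normal velocity are continuous at the break times. Such a motion is called admissible if each closed smooth piece is. The breaks are removed at the end.

All parameters are powers of a small number $\omega$:
\begin{gather*}
w=\omega^{10},\quad \ell=\omega^{11},\quad \phi_0=\omega^{15},\quad a=\omega^{19},\\
g=\omega^{23},\quad g_0=\omega^{24},\quad d=\omega^{27},\quad \varepsilon=\omega^{36}.
\end{gather*}
We also put $b=w/4$ and $\Lambda=d/\varepsilon=\omega^{-9}$. From now on $O$ and $o$ refer to $\omega\to0$, and $c,C$ denote positive constants independent of $\omega$.

\subsection{Almost horizontal curves}

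Let $n(\theta)=(\cos\theta,\sin\theta,0)$. If the horizontal projections of the curves have positive curvature, we can use their support functions $h$ and write
\begin{equation}\label{eq:support}
y=hn+h_\theta n'+ze_3,\qquad\rho=h+h_{\theta\theta}>0.
\end{equation}
Here $\theta$ is a real variable, $h$ need not be periodic, and $\rho$ is the radius of curvature of the projection. Put
\[
p=z_\theta/\rho,\quad J=\sqrt{1+p^2},\quad q_1=z_t-ph_{\theta t},\quad q_2=z_{tt}-ph_{\theta tt}.
\]
Then $y_\theta=\rho(n'+pe_3)$, and $n$ and $n_3=(e_3-pn')/J$ form an orthonormal basis of $y_\theta^\perp$. In this basis
\begin{gather*}
V=(h_t,q_1/J),\quad\kappa=\rho(-1,p_\theta/J),\quad V'=(0,\rho p_t/J),\\
A=(h_{tt},q_2/J),\quad W=(0,w/J).
\end{gather*}
If $p\equiv0$, then $M$ is diagonal, and the motion is admissible if and only if
\begin{equation}\label{eq:planar}
h_t>0,\qquad h_{tt}>0,\qquad h_th_{tt}+z_tz_{tt}<w^2.
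\end{equation}

\begin{lem}\label{lem:criterion}
Suppose that $\rho=O(1)$, $h_t=1+o(1)$, $h_{tt}=o(w^2)$, $p=o(1)$, $p_\theta=o(1/w)$, $p_t^2=o(g_0)$, $|q_1|\leq3b$ and $q_2=-(1+o(1))b$. If
\begin{equation}\label{eq:criterion}
h_{tt}+\min(bp_\theta/2,\,2bp_\theta)\geq g_0/2,
\end{equation}
then the motion is admissible for small $\omega$.
\end{lem}

\begin{proof}
Divide the first and third rows and columns of $M$ by $\sqrt\rho$. The resulting entries satisfy $m_{11}=1+o(1)$, $m_{22}\geq w^2/2$ and $m_{12}=o(w)$. So the upper left block is at least $\operatorname{diag}(1/2,w^2/4)$. Furthermore,
\[
2m_{13}^2+4w^{-2}m_{23}^2=O(w^2p_\theta^2+p_t^2)=o(b|p_\theta|+g_0)
\]
and $m_{33}\geq h_{tt}+(1+o(1))bp_\theta$. By \eqref{eq:criterion} the Schur complement of the block is at least $g_0/4$.
\end{proof}

We call an arc, or a field along it, \emph{symmetric} if it is invariant under the reflection $(x_1,x_2,x_3)\mapsto(x_1,-x_2,x_3)$ combined with the reversal of the arc. Let $\gamma$ be a symmetric arc of the form \eqref{eq:support}, with data $h_0,\rho_0,p_0$ on an interval of length $O(1)$. Let
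\[
V=v(n\cos\phi+n_3\sin\phi)
\]
be a symmetric field that is parallel in the normal bundle of $\gamma$. We put $h_1=v\cos\phi$ and define a motion by
\begin{equation}\label{eq:flatten}
h=h_0+th_1+\tfrac12g_0t^2,\qquad z=\bar z(t)+\chi(t)\int^\theta p_0\rho\,\dd\theta.
\end{equation}
Here $0\leq\chi\leq1$ is a fixed function equal to $1$ near $0$ and to $0$ near $\pm1$, and the integral starts at the left end. The function $\bar z$ satisfies $\bar z''=-b$, and $\bar z(0),\bar z'(0)$ are the vertical components of $\gamma,V$ at the left end. By symmetry the integral vanishes at the right end. The curves are horizontal for $t$ near $\pm1$.

\begin{lem}\label{lem:flatten}
Suppose that $\rho_0=O(1)$, $v=1+O(g_0)$, $|p_0|+|\phi|=O(\phi_0)$ and $-C\phi_0\leq p_0'\leq C\Lambda$. Then \eqref{eq:flatten} has curve $\gamma$ and velocity $V$ at $t=0$. It is admissible for $0\leq t\leq1$, and also for $-1\leq t\leq0$ if $\rho_0\geq2$. Moreover,
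\[
h_t=1+O(g_0),\qquad\rho_t=1+o(1),\qquad\int|\rho_t-1|\,\dd\theta=O(g_0).
\]
\end{lem}

\begin{proof}
Since $V$ is parallel, the curves $\gamma+tV$ have the same tangent directions as $\gamma$. So they have support function $h_0+th_1$ and slope $p_0$, which gives the first claim. Computing the rate at which they stretch, we find
\[
h_1+h_1''=vJ^{-2}(\cos\phi-J^{-1}p_0'\sin\phi)=1+O(g_0+\phi_0|p_0'|).
\]
The bounds on $p_0$ and the lower bound on $p_0'$ imply $\int|p_0'|=O(\phi_0)$. Since $\phi_0\Lambda=o(1)$ and $\phi_0^2=o(g_0)$, the stated estimates follow, and $\rho>0$ on the stated intervals.

We have $p=\chi p_0$, $q_1=-bt+O(\phi_0)$ and $q_2=-b+O(\phi_0)$. As $h_{tt}=g_0$ and $b\phi_0=o(g_0)$, Lemma~\ref{lem:criterion} applies.
\end{proof}

\subsection{A saddle function on a branched plane}\label{sub:model}

Let $\mu\geq0$ be smooth, even and compactly supported, with
\[
\int\mu(s)\,\dd s=4,\qquad\int\frac{\mu(s)}{1+s^2}\,\dd s=1.
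\]
Such a function is obtained by dilating an even bump of mass $4$. On the closed lower half-plane $H$ consider
\[
\Gamma(\zeta)=(1+\zeta^2)^{-2}\exp\int\log(\zeta-s)\,\mu(s)\,\dd s.
\]
This function is smooth up to the boundary, has no zeros, and has a double pole at $-i$. The logarithmic derivative of $(\zeta+i)^2\Gamma$ at $-i$ equals $i\int\mu/(1+s^2)-i=0$. So the residue vanishes, and $\Gamma=G'$ for a function $G$ with one simple pole. Near infinity, $\Gamma$ is a real even power series in $1/\zeta$ with constant term $1$. Along $\partial H$ its argument is nondecreasing, is locally constant outside the support of $\mu$, and increases by $4\pi$.

We normalize $G=\zeta+O(1/\zeta)$ and put
\[
\xi=\xi_1+i\xi_2=\int\frac{\dd\zeta}{G'}=\zeta+O(1/\zeta),\qquad f=\re\int G\,\dd\xi.
\]
The metric $|\dd\xi|^2$ is flat away from $-i$, where $\xi$ has local degree three. The boundary $\partial H$ is convex, with curvature $k_0\geq0$ of integral $4\pi$. We have
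\[
\Hess f=\re(\dd G\,\dd\xi)=\re\dd\zeta^2.
\]
Thus $\det\Hess f<0$, and the tangent of $\partial H$ is an eigenvector of $\Hess f$ with an eigenvalue $c_0>0$.

Near infinity, $f-\re\xi^2/2$ is even in $\xi_2$. It is the sum of a multiple of $\log|\xi|$ and a bounded harmonic function. We multiply this difference by a radial cutoff function at a large radius. This changes the Hessian arbitrarily little, and by evenness it preserves the two properties just stated. So we can assume that $f=(\xi_1^2-\xi_2^2)/2$ outside a compact set.

Let $R$ be a large constant, to be fixed below. We enlarge $H$ to a surface $\Sigma$ by attaching the flat collar $\partial H\times[0,2R]$ with metric $(1+k_0u)^2\dd s^2+\dd u^2$, where $s$ is arclength. We extend $\xi$ as a local isometry.

The extension of $f$ that is affine in $u$ has constant gradient along the rays $s=\mathrm{const}$. Its Hessian has the eigenvalue $0$ along the rays and the eigenvalue $c_0/(1+k_0u)$ across them. We instead extend $f_{uu}$ to a smooth negative function that drops very quickly to a very small value, and integrate twice. We choose it independent of $s$ for large $|s|$, and we keep the symmetry $\zeta\mapsto-\bar\zeta$. In this way we arrange the following.

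\begin{enumerate}
\item[(a)] We have $\det\Hess f<0$ on $\Sigma\setminus\{-i\}$.
\item[(b)] For $u\geq1$ the Hessian of $f$ differs by at most $R^{-2}$ from that of the affine extension.
\item[(c)] For some $L$ independent of $R$, the map $\xi$ identifies a part of $\Sigma$ with
\[
\{\xi_2\leq2R\}\setminus\{|\xi_1|<L,\ \xi_2>-L\}.
\]
There $f=\xi_1^2/2-f_0(\xi_2)$ with $f_0''>0$ and $f_0(0)=f_0'(0)=0$. The rest of $\Sigma$ consists of a bounded part of $H$ and the rays over a bounded part of $\partial H$.
\end{enumerate}

\subsection{Inserting two turns}

\begin{lem}\label{lem:turns}
For small $\omega$ there is an admissible motion of a compact arc, of duration $2+o(1)$, with the following properties.
\begin{enumerate}
\item[(i)] At the start the arc is horizontal, $|\theta|\leq\ell$, and
\[
h=3-\sigma,\qquad h_t=1+\sigma,\qquad z_t=b_0.
\]
Here $b_0=(1+o(1))b$ is a constant, and $\sigma$ is supported in $|\theta|\leq\ell/2$ and satisfies $\sigma=o(g_0)$ and $\sigma''=o(1)$.
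\item[(ii)] Near both ends $y=\bar h(t)n(\theta)+\bar z(t)e_3$, where
\[
\bar h'=1+O(g_0),\qquad\bar h''>0,\qquad(\bar h'+g)\bar h''+\bar z'\bar z''<w^2.
\]
\item[(iii)] At the final time the arc is horizontal, $-\ell\leq\theta\leq4\pi+\ell$, and $z_t=-(1+o(1))b$ is constant. Moreover, $h_t=1+O(g_0)$, $\rho_t=1+o(1)$, $1-o(1)\leq\rho\leq8$ and
\[
\int_0^{4\pi}(|\rho-1|+|\rho_t-1|)\,\dd\theta=O(g_0).
\]
\end{enumerate}
\end{lem}

\begin{proof}
All choices below are made symmetrically.

\emph{Step 1: a crease.} Let $\gamma=(4+g_0/2)n+z_0e_3$ for $|\theta|\leq\ell$. We choose $z_0$ even and supported in $|\theta|\leq\ell/2$, with
\[
z_0'=O(d),\qquad-Cd/\ell\leq z_0''\leq16\Lambda,\qquad z_0''=16\Lambda\ \text{ for }|\theta|\leq10L\varepsilon.
\]
The field $\nu=n\cos\phi+n_3\sin\phi$ is parallel if $\phi'=p_0/J$. As $p_0$ is odd, we can take $\phi=\phi_0$ for $|\theta|\geq\ell/2$, and then $\phi=\phi_0+O(d\ell)$.

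Put $v_0=(1+g_0)/\cos\phi_0$. The first piece of our motion is given by Lemma~\ref{lem:flatten} for $(\gamma,v_0\nu)$ and $-1\leq t\leq0$. It satisfies (i) with $\sigma=v_0(\cos\phi-\cos\phi_0)$.

Let $T$ be the unit tangent of $\gamma$ and $N=n_3\cos\phi-n\sin\phi$. The curvature vector of $\gamma$ is $(-n+p_0'n_3/J)/(\rho_0J^2)$. Write it as $-k\nu+P_{11}N$. Since $d/\ell=o(\phi_0)$ and $\phi_0\Lambda=o(1)$, we have
\begin{equation}\label{eq:outer}
k=\tfrac14+o(1),\qquad c\phi_0\leq P_{11}\leq C\Lambda.
\end{equation}
For $|\theta|\leq10L\varepsilon$ we have $P_{11}=(1+o(1))\Lambda$.

\emph{Step 2: a negatively curved surface.} Consider the surface
\[
S_0(\theta,r)=\gamma+\nu\int_0^r\cos\vartheta-N\int_0^r\sin\vartheta,\qquad0\leq r\leq(2R+3L)\varepsilon,
\]
where $\vartheta(r)=d\,\big(f_0'(r/\varepsilon-3L)-f_0'(-3L)\big)$. As $\nu$ and $N$ are parallel, the $r$-lines are geodesics and lines of curvature. Their normal curvature is $-\Lambda f_0''$. The curves $r=\mathrm{const}$ have the same tangent directions as $\gamma$. Since $\vartheta=O(d)$, their geodesic and normal curvatures still satisfy \eqref{eq:outer}.

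Use Cartesian coordinates with origin $S_0(0,3L\varepsilon)$ and axes along $T$, $\partial_rS_0$ and the surface normal there. Divide the first two coordinates by $\varepsilon$ and the third by $d\varepsilon$. Over $|\xi_1|\leq4L$ the rescaled surface converges smoothly, as $\omega\to0$, to the graph of $\xi_1^2/2-f_0(\xi_2)$.

In the unscaled coordinates we map $\Sigma$ to $\mathbb C\times\R$ by
\[
\Phi=\varepsilon\Big(\xi-\frac{d^2}4\chi_1\overline{\int_{-i}^\zeta G^2\,\dd\xi},\ d\cdot f\Big).
\]
Here $\chi_1$ is a fixed cutoff function, equal to $1$ near $-i$ and supported in a small disc. Where $\chi_1=1$, this is the Weierstrass representation of a minimal surface with Gauss map $d\cdot G/2$, cf.\ \cite[Section~8]{Os86}. In units of $\varepsilon$, its metric and Gauss curvature are
\[
\lambda_0^2|\dd\zeta|^2\quad\text{and}\quad-d^2\lambda_0^{-4},\qquad\text{where }\lambda_0=\frac{1+d^2|G|^2/4}{|G'|}\asymp d^2+|\zeta+i|^2.
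\]
Away from $-i$, and in the same units, the metric converges smoothly to $|\dd\xi|^2$ and the second fundamental form is $d\,(\Hess f+o(1))$.

By (c) we can replace the part of $S_0$ over $\{|\xi_1|\leq2L,\ \xi_2\geq-2L\}$ by the corresponding part of $\Phi$. Between the half-strips of sizes $L$ and $2L$ we interpolate the two height functions with a fixed cutoff function. This gives an immersed disc $S$. By (a) its Gauss curvature $K$ is negative. We call the part of $S$ between the two $r$-lines that start at $\xi_1=\pm3L$ the \emph{core}.

\emph{Step 3: crossing the surface.} Since $K<0$ and $k>0$, the geodesics of $S$ normal to $\gamma$ have no focal points. By the Gauss--Bonnet formula they do not meet. So they realize the distance $r$ from $\gamma$. In the collar part of the core we have
\begin{equation}\label{eq:ru}
|r/\varepsilon-u|\leq C
\end{equation}
for small $\omega$, with $C$ independent of $R$. For large $R$ the geodesics therefore exist up to $r=R\varepsilon$.

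We extend the notation $T,\nu,N,k$ to the level curves of $r$. We write $P_{11},P_{12},P_{22}$ for the second fundamental form of $S$ in the frame $T,\nu$. The Riccati equation $\partial_rk=-k^2-K$ gives $k\geq1/5$. We claim that
\begin{equation}\label{eq:strong}
P_{11}^2+P_{12}^2=O(|K|),\qquad ak=o(|K|).
\end{equation}
Outside the core this follows from \eqref{eq:outer}, $P_{12}=0$ and $|K|\geq c\Lambda P_{11}$. In the core the first estimate follows from Step~2.

For the second estimate we use units of $\varepsilon$. Let $\lambda=d^2+|\zeta+i|^2$ near $-i$, extended to the core as a function comparable to $1$ with bounded derivatives. Then $\lambda^{3/2}$ has bounded gradient on $S$, and $|K|\asymp d^2\lambda^{-4}\leq C\lambda^{-3}$. The function $Y=k\lambda^{3/2}$ is initially small and satisfies
\[
\lambda^{3/2}\partial_rY\leq-Y^2+CY+C.
\]
So $Y$ is bounded and $k\leq C\lambda^{-3/2}\leq C|K|/d^2$. In the original units this reads $k\leq C\varepsilon|K|/d^2$. Since $a\varepsilon/d^2=\omega$, we obtain \eqref{eq:strong}.

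The second piece of our motion runs through the level curves from $r=0$ to $r=R\varepsilon$ with speed $v=v_0-at$. With respect to arclength,
\[
V=v\nu,\quad\kappa=-k\nu+P_{11}N,\quad V'=vP_{12}N,\quad A=v^2P_{22}N-a\nu.
\]
Hence $M_{11}=vk$, $M_{12}=0$, $M_{22}\geq va$ and $M_{33}=v^2|K|-ak$. By \eqref{eq:strong}, $k\geq1/5$ and $w^2=o(a)$,
\[
\frac{M_{13}^2}{M_{11}}+\frac{M_{23}^2}{M_{22}}\leq C\Big(w^2k+w^2P_{11}^2+\frac{w^2}aP_{12}^2\Big)=o(|K|).
\]
So this piece is admissible.

\emph{Step 4: the last level curve.} Let $\gamma_1$ be the curve $r=R\varepsilon$. We first consider its part in the core, in units of $\varepsilon$. The constants up to and including \eqref{eq:last} are independent of $R$, provided $\omega$ is small in terms of $R$.

By \eqref{eq:ru} the second half of each normal geodesic lies in the collar. There it is close to a straight segment, along which $u$ is convex and increases by at least $R/2-C$. Hence the angle between $\nu$ and $\nabla u$ on $\gamma_1$ is at most $CR^{-1/2}$. The Riccati equation on this half gives $k\leq3/R$. From (b) we get
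\[
P_{11}\geq\frac{cd}R,\qquad|P_{12}|\leq Cd\Big(\frac{R^{-1/2}}{1+k_0u}+R^{-2}\Big).
\]
The length element of $\gamma_1$ is at most $2(1+k_0u)\dd s$, and $s$ ranges over a bounded interval. Outside the core we have \eqref{eq:outer} and $P_{12}=0$. So all of $\gamma_1$ satisfies the scale invariant estimates
\begin{equation}\label{eq:last}
P_{11}\geq cdk,\qquad\int_{\gamma_1}|P_{12}|\leq\alpha_0:=CdR^{-1/2}.
\end{equation}
We now fix $R$ so large that $P_{11}>12k\alpha_0$, and return to the original units.

Along $\gamma_1$ the tangent planes of $S$ have slope $O(\phi_0)$. Also $k\geq1/5$ and $0<P_{11}\leq C\Lambda$. Hence $\gamma_1$ has the form \eqref{eq:support}, with data
\[
\rho_0\leq6,\qquad p_0=O(\phi_0),\qquad-C\phi_0\leq p_0'\leq C\Lambda.
\]
Outside the core its tangent directions are those of $\gamma$. Inside the core $\nu$ stays close to $\nabla u$, which turns by $4\pi$. So $\theta$ now ranges over $[-\ell,4\pi+\ell]$. The interval $[0,4\pi]$ belongs to the core, and therefore
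\begin{equation}\label{eq:short}
\int_0^{4\pi}\rho_0\,\dd\theta=O(\varepsilon).
\end{equation}

\emph{Step 5: flattening.} The present velocity $V=v\nu$ need not be parallel along $\gamma_1$. By \eqref{eq:last} there is a function $\alpha$ with values in $[\alpha_0,2\alpha_0]$ whose arclength derivative is $P_{12}$. Then
\[
V^*=v(1-4\alpha_0^2)(\nu\cos\alpha-N\sin\alpha)
\]
is parallel and symmetric. For $U=V^*-V$ and $0\leq\varsigma\leq1$ we have
\begin{gather*}
\ip\kappa U\leq v\big(6k\alpha_0^2-\tfrac12P_{11}\alpha_0\big)<0,\\
\ip{V+\varsigma U}U\leq\ip{V^*}U\leq-\alpha_0^2.
\end{gather*}
The third piece of our motion is
\[
\gamma_1+tV+\frac{t^2}{2\tau}U,\qquad0\leq t\leq\tau.
\]
Let $\tau\to0$ with $\omega$ fixed. Then $M_{11}$ has a positive lower bound, $M_{22}$ and $M_{33}$ tend to $+\infty$, and the other entries stay bounded. So this piece is admissible for small $\tau$. It ends at the curve $\gamma_1+\tau(V+U/2)$ with velocity $V^*$.

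For the last piece we apply Lemma~\ref{lem:flatten} to $(\gamma_1,V^*)$ on $0\leq t\leq1$, and add $\tau\chi(t)(V+U/2)$. For small $\tau$ this preserves admissibility, and it does not change the final data. Lemma~\ref{lem:flatten} and \eqref{eq:short} give (iii).

Near the ends all four pieces have the form stated in (ii), with $\bar h'=1+O(g_0)$. By \eqref{eq:planar} we have $\bar h''>0$. To check the last inequality in (ii), put $Q=\bar h'\bar h''+\bar z'\bar z''$. In the first and last pieces $Q\leq w^2/2$ and $\bar h''=O(g_0)$. In the second piece $Q<0$ and $g\bar h''=O(g\phi_0\Lambda)=o(w^2)$. In the third piece $Q\leq-\alpha_0^2/\tau$ and $g\bar h''=O(g\phi_0\alpha_0/\tau)$, and $g\phi_0=o(\alpha_0)$. This proves (ii).
\end{proof}

\subsection{Iteration}

We extend $\sigma$ with period $6\ell$. Let $0\leq\beta\leq1$ be a smooth $6\ell$-periodic function with $\beta''=O(\ell^{-2})$ that vanishes within distance $\ell$ of $6\ell\Z$ and equals $1$ at distance at least $2\ell$. Note that $g\beta''=o(1)$.

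A \emph{standard state} is a horizontal curve of the form \eqref{eq:support}, with $\theta\in\R$, together with a velocity, such that
\[
2\leq\rho\leq4,\qquad h_t=1+\sigma+g\beta,\qquad z_t=b_0,
\]
and $\rho=3-\sigma-\sigma''$ within distance $\ell$ of $6\ell\Z$. An example is given by $h=3-\sigma$. We now construct an admissible motion from any standard state to another one.

On each interval of radius $\ell$ about a point of $6\ell\Z$ we apply a rotated and translated copy of Lemma~\ref{lem:turns}, with time starting at $0$. Elsewhere we use the support function $h(\theta)+tg\beta(\theta)+\bar h(t)-3$ and the vertical velocity $\bar z'(t)$. By (ii) and \eqref{eq:planar} these motions fit together and are admissible.

We continue for one unit of time with horizontal curves, $h_{tt}=g_0$, and the constant vertical acceleration that brings $z_t$ to $b_0+b$. Here $z_tz_{tt}\leq(6+o(1))b^2$, so \eqref{eq:planar} holds.

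Let $h^0,h^1,\rho^0,\rho^1$ denote the resulting values of $h,h_t,\rho,\rho_t$. The $\theta$-line now consists of \emph{new} intervals of length $4\pi$, separated by \emph{old} intervals of length $6\ell$. Everywhere we have
\[
h^1=1+O(g),\qquad\rho^1=1+o(1),\qquad2-o(1)\leq\rho^0\leq10.
\]
On each new interval,
\[
h^1=1+O(g_0),\qquad\int(|\rho^0-2|+|\rho^1-1|)\,\dd\theta=O(g_0).
\]
We return to a standard state in one more unit of time. We first define the horizontal part of this motion.

Put $\hat h=h^0+(h^1+1)/2$ and $m=\hat h+\hat h''-3$. Then $-o(1)\leq m\leq C$, and $\int|m|=O(g_0)$ on each new interval. Let $\varphi\geq0$ be an even bump function supported in $[-w,w]$, with $\varphi=O(1/w)$ and $\int\varphi(\theta)\cos\theta\,\dd\theta=1$. The difference of $\varphi$ and the Dirac measure annihilates $\sin$ and $\cos$. So it equals $\Psi+\Psi''$ for a function $\Psi=O(w)$ supported in $[-w,w]$. With $\psi_1=m*\Psi$ and $m_1=m*\varphi$ we get
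\[
\psi_1+\psi_1''=m_1-m,\qquad\psi_1=O(w\ell),\qquad m_1=O(\ell/w).
\]
At distance more than $w$ from the old intervals we even have $\psi_1=O(wg_0)$ and $m_1=O(g_0/w)$.

Next, near each point of $6\ell\Z$ we solve $\psi_2+\psi_2''=-m_1$ with zero Cauchy data at that point. We cut off the solution between the distances $\ell$ and $2\ell$. Then $\ell^{-2}|\psi_2|+|\psi_2''|$ is at most a constant times the local supremum of $|m_1|$. Put
\[
\psi=\psi_1+\psi_2-\tfrac32\sigma,\qquad\Delta=1+\sigma+g\beta-h^1-g_0.
\]
Everywhere $\psi=O(w\ell)$ and $\Delta=O(g)$. At distance more than $2w$ from the old intervals,
\begin{equation}\label{eq:far}
\psi=o(g_0),\qquad\Delta\geq g\beta-Cg_0.
\end{equation}

Fix a smooth nondecreasing function $\chi$ on $[0,1]$ that equals $0$ near $0$ and $1$ near $1$ and has integral $1/2$. We set
\[
h=h^0+th^1+\tfrac12g_0t^2+\Delta\int_0^t\chi+\chi(t)\psi.
\]
Then $\rho=2+t+(1-\chi)m+o(1)$ lies between $1$ and $C$, and $\rho_t,\rho_{tt}$ are bounded. Also $h_t=1+o(1)$ and
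\[
h_{tt}=g_0+\chi'\Delta+\chi''\psi=o(w^2).
\]
It follows that $h_{\theta t}$ and $h_{\theta tt}$ are bounded. At $t=1$ we have
\[
h=\hat h+\psi_1+\psi_2-\sigma+\tfrac12g\beta,\qquad h_t=1+\sigma+g\beta.
\]
These are the horizontal data of a standard state.

Since $h_{tt}$ can be negative, we have to bend the curves vertically in order to satisfy \eqref{eq:criterion}. Let $I$ be an interval of radius $r_1$, and let $3r_1/2\leq r_2\leq1$. Choose a function $\pi_I$ with $|\pi_I|\leq2r_1$, $0\leq\pi_I'\leq1$ and $\pi_I'=1$ on $I$. Choose a cutoff function $\chi_I$ that equals $1$ on $I$, is supported in the concentric interval of radius $r_2$, and satisfies $\chi_I'=O(1/r_2)$. Put
\[
p_I=\Big(\pi_I-\frac{\int\pi_I\chi_I\rho\,\dd\theta}{\int\chi_I\rho\,\dd\theta}\Big)\chi_I,\qquad z_I=\int_{-\infty}^\theta p_I\rho\,\dd\theta.
\]
Both functions are supported in the larger interval. They are $O(r_1)$ together with their first two time derivatives. Moreover, $\partial_\theta p_I=1$ on $I$, and $-Cr_1/r_2\leq\partial_\theta p_I\leq C$ everywhere.

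Let $z_1$ be the sum of the $z_I$ centered at the midpoints of the old intervals, with $(r_1,r_2)=(4w,1)$. Let $z_2$ be the sum of those centered at $6\ell\Z$, with $(r_1,r_2)=(2\ell,3\ell)$. Let $\chi_0$ be a cutoff function in $(0,1)$ that equals $1$ on the support of $\chi'$. For a large constant $C_1$ we define, up to an additive constant,
\[
z=(b_0+b)t-\tfrac12bt^2+\frac{C_1}b\big(w\ell\,\chi_0(t)z_1+g_0\,\chi'(t)z_2\big).
\]
Then $p$ and $p_t$ are $O(w\ell)$, and $p_\theta=O(\ell)$. So all assumptions of Lemma~\ref{lem:criterion} other than \eqref{eq:criterion} hold.

The minimum in \eqref{eq:criterion} is a superadditive function of $p_\theta$, so we can estimate the contributions of $z_1$ and $z_2$ separately. On the intervals of radius $4w$, the contribution of $z_1$ is $C_1w\ell\chi_0/2$. For large $C_1$ and small $\omega$ it dominates $|\chi'\Delta+\chi''\psi|$ and the contribution of $z_2$.

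Elsewhere \eqref{eq:far} holds, and $z_1$ contributes at least $-CC_1w^2\ell=-o(g_0)$. Where $\beta<1$, the contribution of $z_2$ is $C_1g_0\chi'/2$, which dominates the negative part of $\chi'\Delta$. Where $\beta=1$, it is at least $-CC_1g_0\chi'$, while $\chi'\Delta\geq g\chi'/2$ and $g_0=o(g)$. This proves \eqref{eq:criterion}. The motion is therefore admissible, and it ends in a standard state.

\begin{proof}[Proof of Proposition~\ref{prop:motion}]
Fix a sufficiently small $\omega$ and repeat the above cycle, starting from $h=3-\sigma$. This gives an admissible motion for $t\geq0$.

Because $m_1$ is the convolution of a uniformly bounded function with a fixed bump, the derivatives of $\rho$ in the successive standard states have bounds independent of the cycle. The compact piece from Lemma~\ref{lem:turns} is always the same. All other pieces have $\rho$ bounded above and away from zero, have uniformly bounded derivatives of $\rho,h_t,z_t,p$, and satisfy \eqref{eq:planar} or Lemma~\ref{lem:criterion} with uniform margins. So the smooth pieces are uniformly admissible with common constants. The break times are uniformly separated.

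In the normal parametrization, $y$ and $y_t$ and all their $\theta$-derivatives are continuous at the break times. We mollify in $t$ near these times, with a fixed small width. Then $y_{tt}$ is arbitrarily close to a convex combination of its nearby one-sided values, and the other derivatives in \eqref{eq:B} change arbitrarily little. Since \eqref{eq:M} is affine in $A$, the result is a smooth uniformly admissible motion for $t\geq0$.

Finally, we parametrize $y(\cdot,t+j)$ by arclength at $t=0$ and translate it so that it passes through the origin. By the Arzel\`a--Ascoli theorem a subsequence converges smoothly on compact sets as $j\to\infty$. The limit is a uniformly admissible motion on $\R\times\R$.
\end{proof}

\end{document}
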